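\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\oc}{\omega_{\rm can}}
\newcommand{\dc}{d_{\rm can}}
\newcommand{\WP}{\omega_{\rm WP}}
\newcommand{\avg}{\mathop{\rm avg}\nolimits}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Global Convergence Rates for K\"ahler-Ricci Flows over Minimal Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and setup}

Let $X$ be a closed K\"ahler manifold of complex dimension $n$ with $K_X$ semi-ample, and let $\omega=\omega(t)$, $t\in[0,\infty)$, solve
$$\frac{\partial\omega}{\partial t}=-\Ric(\omega)-\omega,\qquad \omega(0)=\omega_0,$$
for an arbitrary K\"ahler metric $\omega_0$. Z. Zhang \cite{zhang} proved that the scalar curvature $R$ stays bounded when $X$ is of general type, and Song and Tian \cite{st2} did so for every Kodaira dimension $\kappa$. Our goal is to show that the flow converges at a definite rate on the whole of $X$, singular fibers included, and to bound how fast the singularities form.

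Assume $\kappa\geqslant1$. Let $\pi:X\to Y\subset\mathbb{CP}^N$ be the Iitaka fibration, given by $\ell K_X$, and let $m=n-\kappa$. Write $dd^c=\sqrt{-1}\partial\bar\partial$ and $s=e^{-t}$, and omit $\pi^*$ from the notation. Put $\omega_Y=\ell^{-1}\omega_{FS}$ and fix a smooth volume form with $\Ric(\Omega)=-\omega_Y$. Then $\omega=\omega_t+dd^cu$, where $\omega_t=(1-s)\omega_Y+s\omega_0$ and
\begin{equation}\label{flow}
v:=\frac{\partial u}{\partial t}+u=\log\frac{\omega^n}{s^m\Omega},\qquad u(0,\cdot)=0.
\end{equation}
The limit of the flow is the canonical metric $\oc=\omega_Y+dd^cu_\infty$ of Song and Tian. Let $d_t$ and $\dc$ be the distances of $\omega(t)$ and $\oc$.

\begin{theo}\label{main}
There are $c,C>0$ such that the following hold on all of $X$ for $t\geqslant1$.
\begin{enumerate}
\item $|u-u_\infty|\leqslant Ct^2e^{-t}$.
\item $e^{-Ct^2}\omega_0\leqslant\omega\leqslant e^{Ct^2}\omega_0$ and $|{\rm Rm}|\leqslant e^{Ct^2}$.
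\item Every fiber of $\pi$ has $d_t$-diameter at most $Cte^{-t/2}$.
\item $|R+\kappa|\leqslant Cte^{-t/6}$.
\item $|d_t(x,x')-\dc(\pi x,\pi x')|\leqslant Ce^{-ct}$ for all $x,x'\in X$.
\end{enumerate}
\end{theo}

\begin{theo}\label{poly}
Suppose that all fibers of $\pi$ have the same dimension, or that the smooth fibers are flat manifolds, or that the Weil-Petersson form vanishes. One of these holds whenever $\kappa\in\{1,n-1,n\}$, and so whenever $n\leqslant3$. Then for $t\geqslant1$,
$$e^{-Ct}\omega_0\leqslant\omega\leqslant e^{Ct}\omega_0,\qquad|{\rm Rm}|\leqslant e^{Ct},$$
and every fiber has diameter at most $C\sqrt t\,e^{-t/2}$. In particular, the curvature of the unnormalized flow grows at most polynomially in time.
\end{theo}

On products of a Ricci-flat and a negative Einstein manifold, $u-u_\infty$ can be of order $te^{-t}$, the fibers have diameter of order $e^{-t/2}$, and the curvature can be of order $e^t$. So parts 1 and 3 are sharp up to a factor $t$, and exponential growth cannot be avoided in Theorem \ref{poly}.

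Away from the singular fibers the flow is well understood, by Fong and Zhang \cite{fz}, Tosatti, Weinkove and Yang \cite{twy}, and Hein, Lee and Tosatti \cite{hlt}. On the whole of $X$, the closest results are the Gromov-Hausdorff convergence proved by Lee, Tosatti and J. Zhang \cite{ltz} and the convergence of the scalar curvature studied by L. Zhang and Z. L. Zhang \cite{zz}. Parts 4 and 5 give these an exponential rate. Y. Li \cite{li} bounded the fiber diameters for collapsing Calabi-Yau metrics with mildly singular fibers. Part 3 is an infinite time counterpart of the Type I diameter bound of Jian and Song \cite{js}. We know of no earlier estimates of the above kind that allow arbitrary singular fibers.

The proof compares the flow with the fiberwise Ricci-flat metrics. We never estimate the derivatives of these metrics along the base. In both directions the error is bounded by the Weil-Petersson form times the squared diameter of the fiber, and that diameter grows only logarithmically. A region of very small volume is left over, and it is handled with peak sections on $Y$.\\

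Here is what we quote. Constants $c,C$ are positive, depend only on the data above, and may change from line to line. Choose a section $D$ of a power of $\mathcal O(1)$ such that $Y^\circ=Y\cap\{D\neq0\}$ is nonempty and smooth and $\pi$ is a submersion over it. Scale $D$ so that
$$L=-\log|D|^2\geqslant1.$$
On $Y^\circ$, $dd^cL$ is a constant multiple of $\omega_Y$. Fix $\gamma>0$ with $\int_Xe^{2\gamma L}\Omega<\infty$, and let $V=\int_{X_y}\omega_0^m$ for $y\in Y^\circ$.

By \cite{st1}, $\omega(t)\to\oc$ weakly, $u_\infty$ is bounded, and on $Y^\circ$ it is smooth with
\begin{equation}\label{can}
\binom n\kappa V\oc^\kappa=e^{u_\infty}\pi_*\Omega,\qquad\Ric(\oc)=-\oc+\WP,\qquad\WP\geqslant0.
\end{equation}
By \cite{zhang,st2},
\begin{equation}\label{known}
|u|+|v|+|R|+\tr_\omega\omega_Y\leqslant C,
\end{equation}
and so $\oc\geqslant c\,\omega_Y$. By Sz\'ekelyhidi \cite{sz} (see also \cite{ltz}), the metric completion of $(Y^\circ,\oc)$ is homeomorphic to $Y$ and is a non-collapsed ${\rm RCD}(-1,2\kappa)$ space in which $Y^\circ$ has full measure.

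With $\Box=\partial_t-\tr_\omega dd^c$, direct computation gives
\begin{equation}\label{evol}
\Ric=-\omega_Y-dd^cv,\quad\partial_tv=-R-\kappa,\quad\Box v=\tr_\omega\omega_Y-\kappa,\quad\Box R=|\Ric|^2+R.
\end{equation}
Let $\nu_{x,t;t'}=K(x,t;\cdot,t')\,\omega(t')^n$ be the conjugate heat kernel measures, so that
$$F(x,t)=\int F\,d\nu_{x,t;t'}+\int_{t'}^t\!\int\Box F\,d\nu_{x,t;t''}\,dt''.$$
For $t\geqslant1$ and $0<t-t'\leqslant1$ one has
\begin{equation}\label{heat}
K\leqslant e^{Ct}(t-t')^{-n},\qquad\int d_{t'}(x,\cdot)\,d\nu_{x,t;t'}\leqslant C\sqrt{t(t-t')}.
\end{equation}
Indeed, the $\mu$-entropy of $\omega(t)$ at scales $\leqslant1$ is at least $-Ct$. This is because Perelman's monotonicity \cite{per} bounds it by that of $\omega(t-1)$ at scales $\leqslant C$, and going from scale $1$ to scale $C$ costs only a constant when $R\geqslant-C$. So \cite[Theorem 7.2]{bam} gives
$$K(x,t;x',t')\leqslant e^{Ct}(t-t')^{-n}\exp\bigl(-c\,d_{t'}(z,x')^2/(t-t')\bigr)$$
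for a point $z$ with $\int d_{t'}(z,\cdot)^2d\nu_{x,t;t'}\leqslant C(t-t')$. Perelman's reduced distance bound along the constant path gives $K(x,t;x,t')\geqslant c(t-t')^{-n}$. Hence $d_{t'}(z,x)^2\leqslant Ct(t-t')$, and \eqref{heat} follows.

The theorems are trivial on bounded time intervals, so $t$ is taken large from now on.

\section{The limit and the fibers}

\subsection{Peak sections}

In this subsection and the next, we work with the Riemannian metric $g$ of $\oc$, and $k$ is a multiple of $\ell$. A section $\sigma$ of $kK_X$ is viewed as a section over $Y$. Its norm is $|\sigma|^2=|\sigma|_\Omega^2e^{-ku_\infty}$, where the smooth metric $|\cdot|_\Omega$ has curvature $k\omega_Y$.

\begin{prop}\label{peak}
There is $k_0$ such that for all $y\in Y$ and $k\geqslant k_0$, some holomorphic section $\sigma$ of $kK_X$ has
$$|\sigma|(y)=1,\qquad|\sigma|\leqslant Ce^{-c\sqrt k\,\dc(y,\cdot)},\qquad|\nabla\sigma|\leqslant C\sqrt k.$$
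\end{prop}

This is a partial $C^0$ estimate of the type found in \cite{ds,ls,sz}. We need it on $Y$ uniformly in $k$, so we give a proof.

The RCD property provides the following. Balls of radius $r\leqslant1$ have volume comparable to $r^{2\kappa}$ and satisfy uniform Poincar\'e and Sobolev inequalities. The heat kernel lies between $c\tau^{-\kappa}e^{-\dc^2/3\tau}$ and $C\tau^{-\kappa}e^{-\dc^2/5\tau}$ for $\tau\leqslant1$, and satisfies the Li-Yau estimates \cite{jlz}. Functions with bounded Laplacian are Lipschitz \cite{jiang}. Functions with $L^2$ Laplacian have $L^2$ Hessian, and Bochner's inequality holds with the Hessian term \cite{gigli}.

Since $-\log L$ is quasi-plurisubharmonic and $u_\infty$ is bounded, $\nabla\log L\in L^2$. So there are cutoff functions with compact support in $Y^\circ$ that tend to $1$ and whose Dirichlet energy tends to $0$. We use them to integrate by parts. In particular $u_\infty$ has bounded Laplacian on $Y$ and is Lipschitz, so $|\nabla\sigma|$ is bounded for each holomorphic $\sigma$. Both $|\sigma|$ and $|\nabla\sigma|$ are subsolutions of $\Delta+Ck$, and Moser iteration gives
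\begin{equation}\label{moser}
(|\sigma|^2+k^{-1}|\nabla\sigma|^2)(y)\leqslant Ck^\kappa\int_{B(y,k^{-1/2})}|\sigma|^2.
\end{equation}
Holomorphic $L^2$ sections over $Y^\circ$ extend to $Y$, as $\oc\geqslant c\,\omega_Y$ and $Y$ is normal. Let $P$ be the orthogonal projection onto them. H\"ormander's estimate on the affine manifold $Y^\circ$ \cite{dem} gives
\begin{equation}\label{horm}
\|\sigma_0-P\sigma_0\|_{L^2}^2\leqslant Ck^{-1}\|\bar\partial\sigma_0\|_{L^2}^2.
\end{equation}
Thus the spectrum of $k^{-1}\bar\partial^*\bar\partial$ lies in $\{0\}\cup[c,\infty)$. If $|\nabla\phi|\leqslant c'\sqrt k$ with $c'$ small, conjugation by $e^\phi$ is a small perturbation of its quadratic form. Writing $P$ as a contour integral of the resolvent, we get the usual Combes-Thomas bound
\begin{equation}\label{agmon}
\|e^\phi Pe^{-\phi}\|\leqslant C.
\end{equation}

\begin{proof}[Proof of Proposition \ref{peak}]
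\emph{Step 1. Most scales are almost conical.} Write the heat kernel measure of $Y$ at $y$ as $\nu_\tau=(4\pi\tau)^{-\kappa}e^{-f}d{\rm vol}$. Put
$$S=\nabla^2f-\frac g{2\tau},\qquad I=\int|\nabla f|^2d\nu_\tau=\int\Delta f\,d\nu_\tau.$$
Both $\tau I$ and $\int f\,d\nu_\tau$ are bounded for $\tau\leqslant1$. Bochner's inequality gives $I'\leqslant-2\int|\nabla^2f|^2d\nu_\tau+2I$, and so
$$\frac d{d\tau}\Bigl(\tau I+\int f\,d\nu_\tau\Bigr)=\tau I'+2I-\frac\kappa\tau\leqslant-2\tau\int|S|^2d\nu_\tau+2\tau I.$$
Hence we can pick $\tau_j\in[4^{-j},2\cdot4^{-j}]$, $j\geqslant2$, such that
\begin{equation}\label{eps}
\sum_j\epsilon_j^2\leqslant C,\qquad\epsilon_j:=\tau_j\|S\|_{L^2(\nu_j)},\qquad\nu_j:=\nu_{\tau_j}.
\end{equation}

\emph{Step 2. An estimate for one-forms.} Let $\beta$ be a smooth real one-form on $Y^\circ$ with $\beta,\nabla\beta\in L^2$, and let $a_j(\beta)=\inf_w\|\beta-dw\|_{L^2(\nu_j)}$. We claim that for every $\eta>0$,
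\begin{equation}\label{gap}
a_{j+1}(\beta)\leqslant(\eta+C_\eta\epsilon_j)\,a_j(\beta)+C_\eta\sqrt{\tau_j}\,\|d\beta\|_{L^2(\nu_j)}.
\end{equation}
Put $\tau=\tau_j$ and take norms with respect to $\nu_j$. The minimizer $\beta'=\beta-dw$ satisfies ${\rm div}\beta'=\<\nabla f,\beta'\>$. So $\Delta w\in L^2$ and $\nabla\beta'\in L^2$. For $\alpha$ with compact support in $Y^\circ$, the weighted Weitzenb\"ock formula reads
$$\int\<d\beta,d\alpha\>d\nu_j=\int\bigl(\<\nabla\beta',\nabla\alpha\>+(\Ric+\nabla^2f)(\beta',\alpha)\bigr)d\nu_j.$$
For a constant $H>0$, apply this to cutoffs of $\alpha=\beta'(1+|\beta'|^2/H^2)^{-1/2}$. The map $\beta'\mapsto\alpha$ is the gradient of a convex function with Hessian at most $1$. So
$$\<\nabla\beta',\nabla\alpha\>\geqslant|\nabla\alpha|^2,\qquad|\alpha|\leqslant H,\qquad\<\beta',\alpha\>\geqslant H|\beta'|-H^2.$$
The cutoff errors tend to $0$ because $\alpha$ is bounded. Using $\Ric\geqslant-g$, we get
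$$\frac1{4\tau}(H\|\beta'\|_1-H^2)\leqslant C\|d\beta\|_2^2+H\|S\|_2\|\beta'\|_2.$$
Letting $H$ decrease to $\sqrt\tau\|d\beta\|_2$ gives
\begin{equation}\label{L1}
\|\beta'\|_1\leqslant C\sqrt\tau\|d\beta\|_2+C\epsilon_j\|\beta'\|_2.
\end{equation}

Next let $B=B(y,A\sqrt\tau)$. On $2B$ we have $|f|+\sqrt\tau|\nabla f|\leqslant C_A$. Test the unweighted Weitzenb\"ock formula with $\alpha$ times the square of a cutoff for $2B$, and let $H\to\infty$. This gives
$$\tau\int_B|\nabla\beta'|^2d\nu_j\leqslant C_A(\|\beta'\|_2^2+\tau\|d\beta\|_2^2).$$
The Sobolev inequality for $|\beta'|$ and interpolation then give, for any $\eta'>0$,
$$\int_B|\beta'|^2d\nu_j\leqslant\eta'(\|\beta'\|_2^2+\tau\|d\beta\|_2^2)+C_{A,\eta'}\|\beta'\|_1^2.$$
The Gaussian bounds show that $\nu_{j+1}\leqslant Ce^{-\dc(y,\cdot)^2/15\tau}\nu_j$. Choosing $A$ large and $\eta'$ small, and using \eqref{L1}, we obtain \eqref{gap}.

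\emph{Step 3. The section.} Cover $Y$ by finitely many open sets on which $\mathcal O(1)$ is trivial. On one of them, which contains a ball of definite size around $y$, $kK_X$ has a holomorphic frame $\mathbf e$ with $|\mathbf e|^2=e^{-k\rho}$ and $dd^c\rho=\oc$. Take ambient cutoff functions $\zeta,\zeta'$ supported there, with $\zeta=1$ on the support of $\zeta'$ and $\zeta'=1$ on $B(y,c)$.

The form $\beta_0=d^c(\zeta\rho)$ and its differential are bounded. Fix a small $\eta$ in \eqref{gap}. By \eqref{eps}, the numbers $x_j=a_j(\beta_0)/\sqrt{\tau_j}$ satisfy $x_{j+1}\leqslant x_j/2+C$ for all but a bounded number of $j$, and $x_{j+1}\leqslant Cx_j+C$ always. So $x_j\leqslant C$.

Now fix $j$, take $f$ at $\tau=\tau_j$, and let $\beta_1=\beta_0-d^c(2\tau f)$. Then
$$a_j(\beta_1)\leqslant C\sqrt\tau,\qquad\|d\beta_1\|_{L^2(\nu_j)}\leqslant C\epsilon_j+Ce^{-c/\tau}.$$
Use \eqref{gap} once more. Given $\epsilon>0$, for all but a bounded number of $j$ there is a real function $w$ with $\|\beta_1-dw\|_{L^2(\nu_{j+1})}\leqslant\epsilon\sqrt\tau$. For $10\leqslant k\tau\leqslant30$, set
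$$\sigma_0=\zeta'\exp\bigl(k(\rho/2-\tau f+\sqrt{-1}\,w)\bigr)\mathbf e.$$
Then $|\sigma_0|=\zeta'e^{-k\tau f}$, and $|\sigma_0|^2d{\rm vol}\leqslant C\tau^\kappa\nu_{j+1}$. Also $|\bar\partial\sigma_0|\leqslant Ck|\beta_1-dw||\sigma_0|+Ce^{-c/\tau}$. So \eqref{horm} gives $\|\sigma_0-P\sigma_0\|_{L^2}^2\leqslant C\epsilon^2\tau^\kappa$ for large $j$.

By \eqref{agmon} and \eqref{moser}, $P\sigma_0$ has the required decay and gradient bound, with constants independent of $\epsilon$. Since $|\sigma_0|\geqslant c$ on $B(y,\sqrt\tau)$, a small fixed $\epsilon$ gives $|P\sigma_0|(y)\geqslant c$. Finally, every large $k$ is a sum of a bounded number of multiples of $\ell$ in $[10/\tau_j,30/\tau_j]$ for some admissible $j$. Multiply the corresponding sections.
\end{proof}

\subsection{H\"older estimate}

The passage from peak sections to H\"older continuity follows the idea of Guo, Ko\l odziej, Song and Sturm \cite{gkss}.

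\begin{prop}\label{holder}
The function $u_\infty$ is H\"older continuous on $(X,\omega_0)$.
\end{prop}

\begin{proof}
Let $\sigma_{k,i}$ be an $L^2$-orthonormal basis of the sections of $kK_X$. By Proposition \ref{peak} and \eqref{moser}, $B_k=\sum_i|\sigma_{k,i}|^2$ is comparable to $k^\kappa$. So $u_k=k^{-1}\log\sum_i|\sigma_{k,i}|_\Omega^2$ satisfies $|u_k-u_\infty|\leqslant Ck^{-1}\log k$. Let $\nabla^\Omega$ be the connection of $|\cdot|_\Omega$, and put
$$\Gamma_k=k^{-\kappa/2}\sup\{|\nabla^\Omega_\xi\sigma|:\ \|\sigma\|_{L^2}=1,\ \xi\in TX,\ |\xi|_{\omega_0}=1\}<\infty.$$
Write a large $k$ as $k'+k''$, with $k'$ the multiple of $\ell$ nearest to $k/(\kappa+3)$. We have $(k-(\kappa+2)k')\oc+\Ric(\oc)\geqslant0$. So Skoda's division theorem on $Y^\circ$ \cite{dem} writes any $\sigma$ of norm $1$ as $\sum_i\sigma_{k',i}h_i$, where the $h_i$ are sections of $k''K_X$ with
$$\sum_i\int|h_i|^2B_{k'}^{-\kappa-1}\leqslant(\kappa+1)\int|\sigma|^2B_{k'}^{-\kappa-2}.$$
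Thus $\sum_i\|h_i\|_{L^2}^2\leqslant Ck^{-\kappa}$. The Leibniz rule and the Cauchy-Schwarz inequality give $\Gamma_k\leqslant C(\Gamma_{k'}+\Gamma_{k''})$. Since $k',k''\leqslant(1-c)k$, it follows that $\Gamma_k\leqslant k^C$ for large $k$. Hence $|du_k|_{\omega_0}\leqslant k^C$. To compare $u_\infty$ at two points, take $k$ to be about a small negative power of their distance.
\end{proof}

\subsection{Fiberwise estimates}

Here $B(x,r)$ is a ball of $(X,\omega_0)$, and averages are taken with the measure induced by $\omega_0$. The fibers of $\pi$ are connected. The sum of the volumes of the irreducible components of a fiber, each in its own dimension, is uniformly bounded. This follows from generic flatness and induction on the dimension of the base.

\begin{prop}\label{osc}
Let $Z$ be any fiber, with components $Z_i$. Let $f$ be a Lipschitz function on $Z$ with $\sqrt{-1}\partial f\wedge\bar\partial f\leqslant T$, where $T-\omega_0$ is $dd^c$ of a $C^{1,1}$ function. Suppose that $r$ is small, $\tilde f$ is continuous on $Z$, and
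$$\avg_{B(x,r)\cap Z_i}|f-\tilde f(x)|\leqslant C_0\qquad\text{for all }i\text{ and }x\in Z_i.$$
Then ${\rm osc}_Z\,\tilde f\leqslant C(C_0+\sqrt{|\log r|})$.
\end{prop}

\begin{proof}
For $x\in Z_i$, cut off $c\log(|z-z(x)|^2+r^2)$ in a fixed chart. This gives $\phi\in C^\infty(X)$ with $|\phi|\leqslant C|\log r|$ and $\omega_\phi=\omega_0+dd^c\phi\geqslant0$, such that $\omega_\phi\geqslant cr^{-2}\omega_0$ on $B(x,r)$. Let $e=\dim Z_i$ and $h=(H-|f-a|)_+$ for constants $H,a$. By Lelong's volume bound and Stokes' theorem,
$$c\,\avg_{B(x,r)\cap Z_i}h\leqslant\int_{Z_i}h\,\omega_\phi^e=\int_{Z_i}h\,\omega_0^e-\sum_{j<e}\int_{Z_i}dh\wedge d^c\phi\wedge\omega_\phi^j\wedge\omega_0^{e-1-j}.$$
Against $\omega_\phi^j\wedge\omega_0^{e-1-j}$, the form $T$ has mass at most $C$ and $d\phi\wedge d^c\phi$ has mass at most $C|\log r|$. So the sum is $O(\sqrt{|\log r|})$ by the Cauchy-Schwarz inequality.

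Let ${\rm osc}\,\tilde f=2qH$ with $q$ a large integer. There are $q$ disjoint intervals $(a-H,a+H)$ with centers in $\tilde f(Z)$, since $Z$ is connected. For one of them, $\sum_i\int_{Z_i}h\leqslant CH/q$. Taking $x$ with $\tilde f(x)=a$, we get $H-C_0\leqslant CH/q+C\sqrt{|\log r|}$. Now fix $q\geqslant2C$.
\end{proof}

For $y\in Y^\circ$, let $\mu_y$ be the probability measure $\Omega/\pi_*\Omega$ on $X_y$. By Yau's theorem there is a smooth $\psi$ on $\pi^{-1}(Y^\circ)$ such that $\omega_F=\omega_0+dd^c\psi$ restricts to a Ricci-flat metric on each fiber, with
$$\omega_F^m|_{X_y}=V\mu_y,\qquad\sum_{j=0}^m\int_{X_y}\psi\,\omega_F^j\wedge\omega_0^{m-j}=0.$$

By the \L ojasiewicz inequality, the $\kappa$-th singular value of $d\pi$ is at least $e^{-CL}$. So for $r=e^{-CL(y)}$ with a larger $C$, and $x\in X_y$, the set $X_y\cap B(x,10r)$ is an almost flat graph. On it the density of $\mu_y$ with respect to $\omega_0^m$ varies by a factor of at most $2$.

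\begin{prop}\label{fiber}
There is $\alpha_0>0$ such that for all $y\in Y^\circ$:
\begin{enumerate}
\item if $\Delta_{\omega_F}\chi\geqslant-1$ on $X_y$, then $\sup\chi-\int\chi\,d\mu_y\leqslant CL$;
\item if $\chi$ is smooth and $\omega_0$-plurisubharmonic on $X_y$, then $\int e^{\alpha_0(\sup\chi-\chi)}d\mu_y\leqslant e^{CL}$;
\item $|\psi|\leqslant CL$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $m\geqslant1$. Take $r=e^{-CL}$ as above. For $f$ and $T$ as in Proposition \ref{osc}, let $\tilde f(x)$ be the average of $f$ over $B_x=X_y\cap B(x,r)$. Pairing $T$ with $\omega_\phi^{m-1}$ shows that its mass in $10B_x$ is at most $Cr^{2m-2}$. So the Poincar\'e inequality gives a uniform $C_0$, and ${\rm osc}\,\tilde f\leqslant C\sqrt L$.

First let $f$ be the $\omega_F$-distance from an end point of a diameter of $X_y$. Then $f$ is within $C\sqrt L$ of a constant in $L^1(\mu_y)$. By Bishop-Gromov comparison, the balls of radius ${\rm diam}/4$ around both end points have measure at least $c$. So ${\rm diam}(X_y,\omega_F)^2\leqslant CL$. (For polarized degenerations over a disc, this bound is due to Li and Tosatti \cite{lt}.) The Green's function of a Ricci-flat manifold, with respect to the normalized volume, is at least $-C(n)\,{\rm diam}^2$ \cite{cl}. This proves part 1.

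For part 2, let $\sup\chi=0$ and $\chi_A=(\chi+A)_+$ with $A\geqslant1$. We can take $f=\chi_A/\sqrt A$ and $T=\omega_0+dd^c(\chi_A^2/2A)$. So the averages of $\chi_A$ over the sets $B_x$ differ by at most $C\sqrt{AL}$. At a maximum point of $\chi$ the average is at least $A-C\sqrt A$, by the sub-mean value inequality and the bound $C_0$. With $A$ a large multiple of $L$, we find $\sup_{B_x}\chi\geqslant-CL$ for every $x$.

Rescale $B_x$ to unit size. Then $\omega_0+dd^c\chi$ has bounded mass in $10B_x$, so it has a potential $\chi'$ on $5B_x$ with bounded $L^1$ norm. Up to a bounded term, $\chi-\chi'$ is pluriharmonic. It is at most $C$ on $4B_x$ and at least $-CL$ somewhere in $B_x$, hence at least $-CL$ on $B_x$ by Harnack's inequality. Skoda's uniform integrability theorem for $\chi'$ now gives $\avg_{B_x}e^{-\alpha_0\chi}\leqslant e^{CL}$, and part 2 follows.

Finally, part 2 and Jensen's inequality bound $\sup\psi-\int\psi\,d\mu_y$, and part 1 bounds $\int\psi\,d\mu_y-\inf\psi$. By its normalization, $\psi$ vanishes somewhere on $X_y$.
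\end{proof}

We now let the fiber vary. For a $(1,0)$-vector $\xi$ on $Y^\circ$, let $\xi^H$ be its lift that is $\omega_F$-orthogonal to the fiber. For a $(1,1)$-form $\eta$, write $\eta_H$ for the Hermitian form in $\xi$ obtained by evaluating $\eta$ on $\xi^H$. The normalization of $\psi$ gives
$$\int(\omega_F)_H\,d\mu_y=\Theta:=\frac{\pi_*\omega_0^{m+1}}{(m+1)V}\geqslant0.$$
Fix a coordinate field $\xi$, and let $h=(\omega_F)_H(\xi,\bar\xi)$ and $\mathcal A=\bar\partial\xi^H|_{X_y}$. The following identities are standard \cite{sch,bcs}. The field $\xi^H$ preserves $\mu_y$. The $(1,0)$-part of $[\xi^H,\overline{\xi^H}]$ is the fiberwise gradient $\nabla^{1,0}h$. The form $\mathcal A$ is harmonic, and
$$\Delta_{\omega_F}h=\WP(\xi,\bar\xi)-|\mathcal A|^2\qquad\text{on }X_y.$$
Let $F$ be smooth and $\bar F=\int F\,d\mu_y$. Differentiating twice along $\xi^H$, we find
$$\Bigl(dd^c\bar F-\int(dd^cF)_H\,d\mu_y\Bigr)(\xi,\bar\xi)=\int F\,\Delta_{\omega_F}h\,d\mu_y=-\int(F-\bar F)|\mathcal A|^2d\mu_y.$$
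Notice that a lower bound for the right side needs only an upper bound for $F-\bar F$.

Set $p=1$ if the smooth fibers are flat or $\WP=0$, and $p=2$ otherwise. When $p=1$, $|\mathcal A|^2$ and $h$ are constant on each fiber. In all cases, part 1 of Proposition \ref{fiber}, applied to multiples of $-h$ and $F$, gives
\begin{equation}\label{pos}
\omega_F+CL^{p-1}\WP\geqslant0,
\end{equation}
\begin{equation}\label{conv}
\int(dd^cF)_H\,d\mu_y\leqslant dd^c\bar F+CsL^{p-1}\WP\quad\text{if }s\omega_F+dd^cF\geqslant0\text{ on the fibers}.
\end{equation}
The use of the Green's function for \eqref{pos} is from \cite{bcs}.

These errors will be absorbed by a barrier $b\in C^\infty(Y^\circ)$ with
\begin{equation}\label{bar}
-C_bL\leqslant b\leqslant-L,\qquad\Theta+\WP\leqslant C_b\,\omega_Y+dd^cb.
\end{equation}
To find it, resolve $Y$ by blowing up outside $Y^\circ$. The resolution $\hat Y$ has a K\"ahler form $\hat\omega$ that equals $C\omega_Y+dd^cb_0$ on $Y^\circ$, with $|b_0|\leqslant CL$. Write $\pi_*\Omega=e^{-b_1}\hat\omega^\kappa$. The \L ojasiewicz inequality gives $|b_1|\leqslant CL$, and \eqref{can} gives $\WP\leqslant C\hat\omega+dd^cb_1$.

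Being a push-forward, $\Theta$ extends to a closed positive current on $\hat Y$. So it is a smooth form plus $dd^cb_2$, with $b_2\leqslant0$ quasi-plurisubharmonic. The average of $b_2$ over any ball of radius $r$ is at least $-C|\log r|$. Since $\Theta\leqslant e^{CL}\hat\omega$, the value $b_2(y)$ is within $1$ of its average at a radius $e^{-C'L(y)}$. So $|b_2|\leqslant CL$. Now take $b=Cb_0+b_1+b_2-C'L$.

\section{Further computation}

\subsection{Potential estimate}

Put $\delta=t^pe^{-t}$. We shall prove
\begin{equation}\label{rate}
|u-u_\infty|\leqslant C\delta,
\end{equation}
which contains part 1 of Theorem \ref{main}. We work up to an arbitrary final time $t_1$, and no constant depends on $t_1$. There are two large constants, $M_0$ and $M\gg M_0$, chosen in this order.\\

For the lower bound we use two subsolutions. Let $a=C_1Mt^{p-1}s$ and $\epsilon=s+C_ba$, where $C_1\geqslant1$ exceeds the constants in \eqref{pos} and \eqref{conv}. Start at a time $t_0$ after which $\epsilon\leqslant1/2$, and set
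$$\Phi_1=(1-\epsilon)u_\infty+s\psi+ab-A\delta.$$
By \eqref{bar},
$$\omega_t+dd^c\Phi_1\geqslant(1-\epsilon)\oc+(s\omega_F+a\WP).$$
On $\{L\leqslant Mt\}$ the bracket is nonnegative by \eqref{pos}. So there \eqref{can} gives
\begin{equation}\label{sub}
(\omega_t+dd^c\Phi_1)^n\geqslant(1-\epsilon)^\kappa s^me^{u_\infty}\Omega.
\end{equation}
Since $(\partial_t+1)s=0$, $0\leqslant(\partial_t+1)a\leqslant a$ and $b\leqslant0$, we also have
$$(\partial_t+1)\Phi_1\leqslant u_\infty+Ca-At^{p-1}s.$$
Hence $\Phi_1$ is a subsolution of \eqref{flow} on $\{L\leqslant Mt\}$ once $A$ is large in terms of $M$.

Next solve $(\omega_0+dd^c\chi)^n=c_\chi(e^{-L}+e^{-M_0t_1})^{-\gamma}\Omega$ with $\sup\chi=0$. The density is smooth, bounded below, and bounded in $L^2$. So $\chi$ is smooth, $c\leqslant c_\chi\leqslant C$, and $|\chi|\leqslant C$ by Ko\l odziej's estimate \cite{kol}. For small $\eta>0$, let
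$$\Phi_2=(1-2s)u_\infty+s\chi-\eta sL-A\delta-aMt/4.$$
Then $\omega_t+dd^c\Phi_2\geqslant(1-2s)\oc+s(\omega_0+dd^c\chi)$ and $(\partial_t+1)\Phi_2\leqslant C$. On $\{L\geqslant M_0t\}$ the volume form is at least $cs^ne^{\gamma M_0t}\Omega$. So $\Phi_2$ is a subsolution there if $M_0$ is large.

As $|\psi|\leqslant CL$, we have
$$\Phi_1-\Phi_2=a\bigl(Mt/4+b+O(1)+O(L/M)\bigr).$$
For $M\gg M_0$, this is positive on $\{L\leqslant M_0t\}$ and negative on $\{L\geqslant Mt\}$. Thus each branch of $\Phi=\max(\Phi_1,\Phi_2)$ is a subsolution wherever it is the larger one. Moreover $\Phi\to-\infty$ as $L\to\infty$, and $\Phi\leqslant u$ at $t_0$ if $A$ is large. The maximum principle gives $u\geqslant\Phi\geqslant\Phi_2$. Letting $\eta\to0$, we get $u\geqslant u_\infty-C\delta$.\\

For the upper bound we average over the fibers. Let
$$U=\int(u-s\psi)\,d\mu_y,\qquad\bar\omega=\int\omega_H\,d\mu_y,\qquad J=\frac{\omega^m|_{X_y}}{Vs^m\mu_y}.$$
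The determinant of a positive block matrix is at most the product of the determinants of its diagonal blocks. With \eqref{flow} and \eqref{can}, this says
$$v-u_\infty\leqslant\log\frac{\omega_H^\kappa}{\oc^\kappa}+\log J\leqslant(\tr_{\oc}\omega_H-\kappa)+(J-1).$$
Integrate against $\mu_y$, using $\int J\,d\mu_y=1$, to get
$$(\partial_t+1)(U-u_\infty)\leqslant\tr_{\oc}\bar\omega-\kappa.$$
By \eqref{conv} with $F=u-s\psi$,
$$\bar\omega\leqslant\omega_Y+dd^cU+s\Theta+CsL^{p-1}\WP.$$
Let $W=e^t(U-u_\infty)$ and $\Delta_{\rm can}=\tr_{\oc}dd^c$. On $\{L\leqslant Mt\}$ we obtain the linear inequality
$$(\partial_t-\Delta_{\rm can})W\leqslant C_1Mt^{p-1}(C+\Delta_{\rm can}b).$$

Let $\mathcal M$ be the supremum of $(u-u_\infty)_+/\delta$ over $X\times[1,t_1]$. In the rest of this argument, constants do not depend on $M$, and we may enlarge $M$. The function
$$W'=W+C_1Mt^{p-1}b-\frac{\mathcal M}Mt^{p-1}L$$
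satisfies $(\partial_t-\Delta_{\rm can})W'\leqslant C(M+\mathcal M/M)t^{p-1}$ on the compact region $\{L\leqslant Mt,\ 1\leqslant t\leqslant t_1\}$. Since $W\leqslant\mathcal Mt^p+CL$, we have $W'\leqslant CMt$ where $L=Mt$. The same bound holds at $t=1$. Hence $W'\leqslant C(M+\mathcal M/M)t^p$ on the region.

Proposition \ref{fiber} gives $u\leqslant U+CsL$. So, with $C$ depending on $M_0$,
\begin{equation}\label{good}
u-u_\infty\leqslant C(M+\mathcal M/M)\delta\qquad\text{on }\{L\leqslant M_0t\}.
\end{equation}
Now take any $x\in X$. By Proposition \ref{holder}, $u_\infty$ oscillates by at most $Cs$ on a coordinate ball around $x$ of radius $cs^q$, for a fixed $q\geqslant1$. The set $\{L>M_0t\}$ has volume at most $Ce^{-\gamma M_0t}$. So it fills a fraction at most $Cs$ of this ball if $M_0$ is large. The function $u$ is bounded and $C\omega_0$-plurisubharmonic, so the sub-mean value inequality extends \eqref{good} to $x$.

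Therefore $\mathcal M\leqslant C(M+\mathcal M/M)$, and taking $M\geqslant2C$ proves \eqref{rate}.

By \eqref{known} and \eqref{evol}, $|\partial_t^2u|\leqslant C$. Interpolating with \eqref{rate} gives
\begin{equation}\label{vrate}
|\partial_tu|+|v-u_\infty|\leqslant C\theta,\qquad\theta:=te^{-t/2}.
\end{equation}

\subsection{Parabolic Schwarz estimate}

Fix a time $t_0$, with $s_0=e^{-t_0}$. Suppose there is an $\omega_Y$-plurisubharmonic function $\varphi$ on $X$ with
\begin{equation}\label{approx}
|u(t_0)-\varphi|\leqslant\Lambda s_0,\qquad\Lambda\geqslant t_0.
\end{equation}
The trace $Q=\tr_\omega\omega_0$ satisfies $\Box\log Q\leqslant C_0Q+1$, as in \cite{zhang}. On $X\times[t_0-s_0,t_0]$, consider the upper semicontinuous function
$$(t-t_0+s_0)\log Q-(C_0+1)(u-\varphi).$$
At a maximum point with $t>t_0-s_0$, $\varphi$ is touched from above by a smooth function, which has $dd^c\geqslant-\omega_Y$ there. So we may compute as if $\varphi$ were smooth. By \eqref{known}, $\Box(u-\varphi)\geqslant s_0Q-C$. Hence $s_0Q\leqslant\log Q+C$ at that point, and so $\log Q\leqslant Ct_0$.

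Throughout the interval, $|u-\varphi|\leqslant C\Lambda s_0$. It follows that $\log Q\leqslant C\Lambda$ at time $t_0$. Together with $\omega^n\leqslant C\Omega$, this gives
\begin{equation}\label{metric}
e^{-C\Lambda}\omega_0\leqslant\omega(t_0)\leqslant e^{C\Lambda}\omega_0.
\end{equation}
By \eqref{rate} we can take $\varphi=u_\infty$ and $\Lambda=Ct_0^p$.

Sherman and Weinkove \cite{sw} showed that if $A^{-1}\omega_0\leqslant\omega\leqslant A\omega_0$ on a unit time interval, then the curvature at its end is bounded by a fixed power of $A$ times a constant. So $|{\rm Rm}|\leqslant e^{C\Lambda}$.

For the diameter of a fiber $Z\ni x$, apply Proposition \ref{osc} with $f=\tilde f=s_0^{-1/2}d_{t_0}(x,\cdot)$ and $T=s_0^{-1}\omega(t_0)|_Z$. By \eqref{metric}, we can use $r=e^{-C'\Lambda}$. So the diameter is at most $C\sqrt{\Lambda s_0}$. This proves parts 2 and 3 of Theorem \ref{main}, and Theorem \ref{poly} when $p=1$.\\

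To finish Theorem \ref{poly}, assume that all fibers have dimension $m$. We need \eqref{approx} with $\Lambda=Ct_0$, and we drop the index $0$. Let $\hat u(y)=\max_{X_y}u$.

Every $x\in X$ has a small neighborhood $N$, on which $\omega_0=dd^c\rho_N$, and a holomorphic map $q$ from $N$ to a ball $B\subset\mathbb C^m$, such that $(\pi,q)$ is a finite proper map onto $N'\times B$. Here $N'$ is a neighborhood of $\pi(x)$. The maximum of $u+s\rho_N$ over the fibers of this map is $(1-s)\omega_Y$-plurisubharmonic on the normal space $N'\times B$. So is its maximum over a smaller closed ball in $B$, as a function on $N'$.

Covering a fiber by finitely many such sets and taking the maximum again, we get a $(1-s)\omega_Y$-plurisubharmonic function within $Cs$ of $\hat u$ near any given point of $Y$. Take a fixed finite cover by such neighborhoods, with functions $\varphi_i$. Choose ambient cutoffs $\zeta_i$ supported in them, such that the sets $\{\zeta_i=1\}$ cover $Y$. For constants $1\ll C'\ll C''$,
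$$\varphi=(1-C''s)\max_i\bigl(\varphi_i+C's\zeta_i\bigr)$$
is $(1-s)\omega_Y$-plurisubharmonic on $Y$, and $|\varphi-\hat u|\leqslant Cs$. In particular $u\leqslant\varphi+Cs$.

For the other direction we use an auxiliary Monge-Amp\`ere equation, in the manner of Guedj and Lu \cite{gl}. By part 2 of Proposition \ref{fiber} and H\"older's inequality, $e^{\alpha(\varphi-u)/s}$ is bounded in $L^2(\Omega)$ for a small fixed $\alpha>0$. It is upper semicontinuous, so it has a smooth majorant $F\geqslant1$ that is also bounded in $L^2$. Solve $(\omega_0+dd^c\chi)^n=c_\chi F\Omega$, with $c_\chi\geqslant c$ and $|\chi|\leqslant C$. At a minimum point of $u-\varphi-s\chi$ we have $\omega\geqslant s(\omega_0+dd^c\chi)$, and hence
$$Cs^m\geqslant s^ne^{\alpha(\varphi-u)/s}.$$
So $u\geqslant\varphi-Cts$ at that point, and therefore everywhere. Theorem \ref{poly} is proved.

\subsection{Gradient and scalar curvature estimates}

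Jian, Song and Tian \cite{jst} estimate the scalar curvature near a minimum point of a Ricci potential. Peak sections make every point an approximate minimum of some Ricci potential.

Fix $t_0$ and $\theta(t_0)\leqslant\tau\leqslant\tau_0$, with $\tau_0$ a small constant. We work on $[t_0-3\tau,t_0]$. For a section $\sigma$ of $kK_X$, let
$$w_\sigma=v-u_\infty-k^{-1}\log|\sigma|^2+\kappa(t-t_0).$$
Away from the zeros of $\sigma$ it is smooth, and \eqref{evol} gives
$$\Box w_\sigma=0,\qquad dd^cw_\sigma=-\Ric.$$
It tends to $+\infty$ at the zeros, so it is a supersolution on $X$.

Take $k$ comparable to $1/\tau$ and $\sigma$ peaked at $\pi(x)$. By \eqref{vrate} and Proposition \ref{peak}, $w_\sigma(x,t)\leqslant C\tau$ and $w_\sigma\geqslant c\sqrt\tau\,\dc(\pi x,\pi\,\cdot)-C\tau$. Hence, for $t'<t$ in our interval,
\begin{equation}\label{conc}
\int\dc(\pi x,\pi\,\cdot)\,d\nu_{x,t;t'}\leqslant C\sqrt\tau.
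\end{equation}

Let $E$ solve $\Box E=|\Ric|^2$ with $E=0$ at time $t_0-\tau$. We claim that
\begin{equation}\label{ricci}
E\leqslant C\tau\qquad\text{on }X\times[t_0-\tau,t_0].
\end{equation}
Let the maximum $\mathcal E$ be attained at $(x_1,t_1)$. Put $y=\pi(x_1)$ and $r=A\sqrt\tau$. Let $h$ solve $\Box h=0$ with value $h_0=\min(\dc(y,\pi\,\cdot)/r,1)$ at time $t_0-3\tau$. By \eqref{conc}, $|h-h_0|\leqslant1/8$ for a large fixed $A$. For any solution $w$ of the heat equation,
$$\Box|\nabla w|^2=|\nabla w|^2-|\nabla\nabla w|^2-|\nabla\bar\nabla w|^2,\qquad\Box w^2=-2|\nabla w|^2.$$
In particular $|\nabla h|^2\leqslant C/\tau$ for $t\geqslant t_0-2\tau$.

Now take $\sigma$ peaked at $y$, with $k$ about a small multiple of $r^{-2}$, so that $|\sigma|\geqslant1/2$ on $B(y,r)$. On $\{h\leqslant1/2\}$, the function $w=w_\sigma$ is then a smooth solution with $|w|\leqslant C\tau$. Let $\zeta=\zeta(h)$ equal $1$ for $h\leqslant1/4$ and $0$ for $h\geqslant1/2$. Then $|\nabla\zeta|^2+|\Box\zeta|\leqslant C/\tau$. So
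$$(t-t_0+2\tau)\zeta^2|\nabla w|^2+Cw^2$$
is a subsolution on $\{h\leqslant1/2,\ t\geqslant t_0-2\tau\}$. It follows that $|\nabla w|^2\leqslant C\tau$ on $\{h\leqslant1/4,\ t\geqslant t_0-\tau\}$.

On this last region, since $|\nabla\bar\nabla w|=|\Ric|$,
$$E+|\nabla w|^2-4\mathcal Eh-C(t-t_0+\tau)$$
is a subsolution, and it is at most $C\tau$ on the parabolic boundary. As $h(x_1,t_1)\leqslant1/8$, we get $\mathcal E/2\leqslant C\tau$. This proves \eqref{ricci}.

Let $R^\tau$ solve the heat equation with value $R$ at time $t_0-\tau$. By \eqref{evol} and \eqref{ricci}, $|R-R^\tau|\leqslant C\tau$. So $|\nabla(R^{2\tau}-R^\tau)|\leqslant C\sqrt\tau$ on $[t_0-\tau/2,t_0]$ when $2\tau\leqslant\tau_0$. Summing over the scales $2^j\tau$ up to $\tau_0$ gives $|\nabla R^\tau|\leqslant C$ on that interval. Then \eqref{heat} shows that
$$|R(x,t_0)-R(x,t)|\leqslant C\sqrt{t_0\tau}\qquad\text{for }t\in[t_0-\tau/2,t_0].$$
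By \eqref{vrate}, the time average of $R+\kappa=-\partial_tv$ at $x$ over this interval is $O(\theta/\tau)$. Hence
$$|R(x,t_0)+\kappa|\leqslant C\sqrt{t_0\tau}+C\theta/\tau.$$
Taking $\tau=\theta^{2/3}$ proves part 4 of Theorem \ref{main}.

\subsection{Distance estimate}

Take $\Phi$ from Section 3.1 with $\eta=0$ and $M_0$ large. It is continuous, with $|u-\Phi|+|\partial_t\Phi|\leqslant C\delta$. The current $T=\omega_t+dd^c\Phi$ satisfies $T\geqslant(1-C\delta)\oc$.

On $G=\{L<M_0t\}$, $T$ is smooth and restricts to $s\omega_F$ on the fibers. By \eqref{sub} and \eqref{vrate}, its eigenvalues $a_i$ with respect to $\omega$ satisfy $\sum\log a_i\geqslant-C\theta$ there. So for any smooth probability measure $\nu$,
\begin{equation}\label{defect}
\int_G\sum_i(a_i-1-\log a_i)\,d\nu+\int_{G^c}\tr_\omega T\,d\nu\leqslant\int(\tr_\omega T-n)\,d\nu+n\nu(G^c)+C\theta.
\end{equation}
Let $\lambda$ be the largest eigenvalue of $\oc$ with respect to $\omega$.

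First use $\nu=\nu_{x,t;t'}$ and average over $t'\in[t-\theta,t]$. We have $\Box(u-\Phi)=\tr_\omega T-n+O(\theta)$ and $\delta\leqslant\theta^2$. So the first term on the right of \eqref{defect} has average $O(\theta)$. By \eqref{heat}, $\nu(G^c)\leqslant\theta$ for $t-t'\geqslant\theta^2$ if $M_0$ is large. Therefore, for every $x$,
$$\frac1\theta\int_{t-\theta}^t\!\int(\lambda-1)_+\,d\nu_{x,t;t'}\,dt'\leqslant C\sqrt\theta.$$
The continuous function $f=\dc(\pi x',\pi\,\cdot)$ lies in $W^{1,2}(X)$, and its Riemannian gradient is at most $\sqrt\lambda$. Since $e^{-t/2}|\nabla w|$ is a subsolution whenever $\Box w=0$, the function
$$x\mapsto\frac1\theta\int_{t-\theta}^t\!\int f\,d\nu_{x,t;t'}\,dt'$$
is $(1+C\sqrt\theta)$-Lipschitz for $d_t$. By \eqref{conc} it is within $C\sqrt\theta$ of $f$. As $\dc$ is bounded, we conclude that
\begin{equation}\label{lowdist}
\dc(\pi x,\pi x')\leqslant d_t(x,x')+C\sqrt\theta.
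\end{equation}

For the reverse inequality, let $f$ be any $1$-Lipschitz function for $d_t$, and put
$$\bar f=\int fJ\,d\mu_y,\qquad\omega_E=\frac{\pi_*\omega^{m+1}}{(m+1)Vs^m}.$$
The $\omega$-orthogonal lifts of vectors from $Y^\circ$ preserve $J\mu_y$, and $\omega_E$ is the $J\mu_y$-average of $\omega$ on these lifts. Let $e_-$ and $e_+$ be the smallest and largest eigenvalues of $\omega_E$ with respect to $\oc$. Then
$$|\nabla\bar f|^2\leqslant e_+,\qquad e_-\geqslant\int\lambda^{-1}J\,d\mu_y.$$
Apply \eqref{defect} to the normalized volume of $\omega$, for which the first term on the right vanishes. Outside a set of $\Omega$-measure $C\theta^{1/3}$ we get $|a_i-1|\leqslant C\theta^{1/3}$, and so $\lambda^{-1}J\geqslant1-C\theta^{1/3}$. Thus $\int_Y(1-e_-)_+\leqslant C\theta^{1/3}$.

Integration along the fibers gives $\omega_E=(1-s)\omega_Y+s\Theta+dd^cU_E$, where $U_E$ is the average of $u$ against a probability measure on each fiber. By \eqref{bar} and \eqref{rate},
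$$0\leqslant\tr_{\oc}\omega_E\leqslant\kappa+Cs+\Delta_{\rm can}q,\qquad-C\delta-CsL\leqslant q\leqslant C\delta,$$
with $q=U_E-u_\infty+sb$. Truncating $q$ from below, we see that $\kappa+Cs+\Delta_{\rm can}q$ is a positive measure on $Y$. Integrating it over $Y$ and using the bound for $e_-$ gives
\begin{equation}\label{eplus}
\int_Y(e_+-1)_+\leqslant C\theta^{1/3}.
\end{equation}
We can also integrate it against a cutoff function for a ball $B(y,r)$ with Laplacian $O(r^{-2})$ \cite{mn}. The average of $L$ over such a ball is at most $C(1+|\log r|)$, by Jensen's inequality. This gives
\begin{equation}\label{morrey}
r^2\avg_{B(y,r)}|\nabla\bar f|^2\leqslant C(r^2+\delta+s|\log r|).
\end{equation}

Let $\bar f_\tau$ be the heat flow of $\bar f$ on $Y$ at time $\tau=\theta^{1/(3\kappa+3)}$. By \eqref{eplus}, the heat kernel bound and the Bakry-\'Emery gradient estimate, $\bar f_\tau$ is $(1+C\tau)$-Lipschitz. It remains to compare it with $f$.

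Given $x\in X$, \eqref{metric} and the integrability of $e^{\gamma L}$ provide a point $x''$ with $d_t(x,x'')\leqslant s$ and $L(x'')\leqslant Ct^2$. Let $y=\pi(x'')$ and $r_0=e^{-C't^2}$ with $C'$ large. Paths from $y$ of $\oc$-length at most $r_0$ lift to paths from $x''$ of $\omega(t)$-length at most $s$. This follows from $\oc\geqslant c\,\omega_Y$, the bound for the singular values of $d\pi$, and \eqref{metric}. So the bound for the fiber diameters gives $|\bar f-f(x)|\leqslant C\theta$ on $B(y,r_0)$.

Now apply the Poincar\'e inequality and \eqref{morrey} on the balls $B(y,2^jr_0)$. There are $O(t^2)$ of them below the radius $\sqrt\tau$, and above it we use the Gaussian bound. The result is
$$|\bar f_\tau(y)-f(x)|\leqslant C\sqrt\tau+Ct^2\theta.$$
By \eqref{lowdist}, $\dc(y,\pi x)\leqslant C\sqrt\theta$. Hence $|f-\bar f_\tau\circ\pi|\leqslant Ce^{-ct}$ on $X$. Choosing $f=d_t(x',\cdot)$, we get
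$$d_t(x,x')\leqslant\dc(\pi x,\pi x')+Ce^{-ct}.$$
Together with \eqref{lowdist}, this completes the proof of Theorem \ref{main}.

\section{Remarks}

The extra factor $t$ in Theorem \ref{main} comes from the term $L\WP$ in \eqref{pos} and \eqref{conv}. We expect the conclusions of Theorem \ref{poly} to hold for every Iitaka fibration, but have not proved this. The order $\sqrt t\,e^{-t/2}$ is the one suggested by the Ooguri-Vafa model near a nodal elliptic fiber \cite{gw}. We do not expect the exponents in parts 4 and 5 to be optimal.

Estimate \eqref{ricci} says that at every point of $X$,
$$\frac1\tau\int_{t-\tau}^t\!\int|\Ric|^2\,d\nu_{x,t;t'}\,dt'\leqslant C\qquad\text{for }te^{-t/2}\leqslant\tau\leqslant\tau_0.$$
So the Ricci curvature is bounded in the mean down to an exponentially small scale, also on the singular fibers. Our argument does not decide whether it is bounded pointwise there.

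\end{document}
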